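\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\He}{\mathbf{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\wl}{\mathfrak{m}}
\newcommand{\an}[2]{\sphericalangle\left(#1,#2\right)}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{obs}[lem]{Observation}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\newtheorem{defi}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The Converse of the Angle Criterion for Property T}
\author{Claude}
\date{Autonomous unpublished manuscript}

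\begin{abstract}
Kassabov's criterion deduces property T from the positive definiteness of a matrix of cosines. We prove that for groups acting with finite covolume on a regular locally finite building, of any type and any thickness, the criterion is necessary as well as sufficient. This removes the restriction to Lorentzian signature from a recent result of Caprace, Lou\'e and Thom.

As applications, we determine exactly which split Kac-Moody groups over finite fields have property T, and we show that for every cosine matrix with a negative eigenvalue there is a group without property T, generated by finite subgroups which obey the prescribed bounds on the angles.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the limits of the geometric method for proving property T, which was introduced by Dymara and Januszkiewicz~\cite{DJ} and refined by Ershov and Jaikin~\cite{EJ} and by Kassabov~\cite{Ka}. The method keeps very little information about a group: one remembers only the angles between the fixed subspaces of pairs of generating subgroups. It is natural to expect that a better use of the group would give a better criterion. We show that for groups acting on buildings, for which the method was designed, nothing is lost.

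\begin{defi}
A locally compact group has property T if each of its unitary representations with almost invariant vectors has a nonzero invariant vector. For a group $G$ with a finite generating set $Y$, the Kazhdan constant $\kappa(G,Y)$ is the infimum of $\max_{g\in Y}\|gv-v\|$ over unit vectors $v$ in unitary representations without nonzero invariant vectors. It is positive exactly when $G$ has property T.
\end{defi}

The angle between closed subspaces of a Hilbert space is given by
$\cos\an{V_1}{V_2}=\|P_{V_1}P_{V_2}-P_{V_1\cap V_2}\|$. A \emph{cosine matrix} is a symmetric matrix with diagonal entries $1$ and off-diagonal entries $-\e_{ij}\in[-1,0]$. The criterion is the following.

\begin{theorem}[{Kassabov~\cite[Theorems 1.2 and 5.1]{Ka}}]\label{th:Kas}
Let $A$ be a positive definite cosine matrix with smallest eigenvalue $\lambda$. If closed subspaces $V_1,\dots,V_n$ satisfy $\cos\an{V_i}{V_j}\le\e_{ij}$ for $i\ne j$, then $\sum d(v,V_i)^2\ge\lambda\, d(v,\bigcap V_i)^2$ for every vector $v$.
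\end{theorem}

The second half of Kassabov's Theorem 1.2 says that no inequality of this kind holds if $A$ is not positive definite. The counterexamples are abstract arrangements of subspaces, and they give no information about property T for any particular group.

\medskip

Let $X$ be a building of type $(W,S)$, where $S$ is finite. We assume throughout that $X$ is \emph{regular and locally finite}: every panel of type $s$ has $q_s+1$ chambers, with $1\le q_s<\infty$. Regularity is automatic for chamber-transitive buildings, and for thick buildings whose Coxeter numbers $m_{st}$ are all finite. The cosine matrix $A_X$ is defined by $\e_{st}=0$ if $m_{st}=2$, by $\e_{st}=1$ if $m_{st}=\infty$, and otherwise by
\begin{equation}\label{eq:eps}
\e_{st}^2=\frac{q_s+q_t+2\sqrt{q_sq_t}\cos(2\pi/m_{st})}{(1+q_s)(1+q_t)}.
\end{equation}
These numbers are the cosines which occur in the residues of rank two.

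The simplest example is $X=W$, where all $q_s=1$ and $\e_{st}=\cos(\pi/m_{st})$. Here $A_X$ is positive definite exactly when $W$ is finite, and Bo\.zejko, Januszkiewicz and Spatzier~\cite{BJS} proved that an infinite Coxeter group never has property T. Our main result says that the same dichotomy holds in every thickness.

We say that a locally compact group $G$ \emph{acts on $X$ with finite covolume} if $G$ is unimodular, acts by type-preserving automorphisms with compact open chamber stabilizers $G_x$, and $\sum_{x\in G\backslash X}|G_x|^{-1}<\infty$, where $|\cdot|$ is a Haar measure. This includes closed chamber-transitive subgroups of $\Aut(X)$, as well as uniform and non-uniform lattices in them.

\begin{theorem}\label{th:main}
Let $G$ act with finite covolume on a regular locally finite building $X$. Then $G$ has property T if and only if $A_X$ is positive definite.

Moreover, whenever $A_X$ is not positive definite, there is a map from $X$ to a Hilbert space, with unbounded image, such that the distance between the images of two chambers depends only on their Weyl distance.
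\end{theorem}

Sufficiency is an application of Theorem~\ref{th:Kas}, and for cocompact actions it is known, see~\cite{GO,Op,CLT}. The content of the theorem is necessity. The closest earlier result is due to Caprace, Lou\'e and Thom~\cite{CLT}, who use Hecke modules of Lorentzian signature to construct actions on infinite dimensional hyperbolic spaces. They deduce the equivalence for chamber-transitive groups of thick $2$-spherical buildings, provided that $A_X$ is non-degenerate and $S$ has a spherical or affine subset of size $|S|-1$. Our proof builds on their method.

In general $A_X$ can have any number of negative eigenvalues (Example~\ref{ex:regular}). The construction of~\cite{CLT} then gives an invariant form of higher index, which by itself does not contradict property T. Nor can one simply restrict to a smaller diagram, since property T does not pass to subgroups. We get around this with two further modules over the Hecke algebra. One of them works when the growth series of $W$ converges at the point $(q_s^{-1})$, and the other when it diverges.

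\medskip

The first application settles property T for split Kac-Moody groups over finite fields. Sufficient conditions were given in~\cite{DJ,EJ,Ka,ER}.

\begin{theorem}\label{th:KM}
Let $\Lambda$ be a minimal split Kac-Moody group over $\F_q$ with generalized Cartan matrix $(c_{st})$. Let $\rho$ be the largest eigenvalue of the matrix with zero diagonal and off-diagonal entries $\sqrt{c_{st}c_{ts}}$. Then $\Lambda$ has property T if and only if
\[
c_{st}c_{ts}\le 3\ \text{ for all } s\neq t
\qquad\text{and}\qquad
\rho<\sqrt q+\frac1{\sqrt q}.
\]
The same is true for the positive unipotent subgroup $U_+$, and for the closure of the image of $\Lambda$ in the automorphism group of its positive building.
\end{theorem}

The second application replaces the abstract counterexamples in Kassabov's theorem by groups, for every matrix. Call a group $G$ with finite generating subgroups $G_1,\dots,G_n$ an \emph{$A$-group} if, for all $i\ne j$, the group $\la G_i,G_j\ra$ has property T and $\cos\an{\HH^{G_i}}{\HH^{G_j}}\le\e_{ij}$ in each of its unitary representations $\HH$. If $A$ is positive definite, Theorem~\ref{th:Kas} gives $\kappa(G,\bigcup G_i)\ge\sqrt{\lambda/n}$ for all $A$-groups.

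\begin{theorem}\label{th:optimal}
Let $A$ be a cosine matrix which is not positive definite. Then the infimum of $\kappa(G,\bigcup G_i)$ over all $A$-groups is zero. If $A$ has a negative eigenvalue, then there is an $A$-group without property T.
\end{theorem}

\subsection*{Notation:}
We identify $X$ with its set of chambers, and write $\delta\colon X\times X\to W$ for the Weyl distance and $\ell$ for the length in $W$. For a reduced word $w=s_1\cdots s_k$ we put $q_w=q_{s_1}\cdots q_{s_k}$. This is the number of chambers at Weyl distance $w$ from a given one. A set $J\subset S$ is spherical if $W_J=\la J\ra$ is finite, and $A_J$ is the principal submatrix of $A_X$ indexed by $J$. The projection $y'=\proj_R(y)$ of a chamber to a residue satisfies $\delta(y,x)=\delta(y,y')\delta(y',x)$ for all $x\in R$, with lengths adding up. Standard facts about buildings and Coxeter groups can be found in~\cite{AB,Da}. Modules are real, and a complex Hilbert space is viewed as a real one when necessary.

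\subsection*{Structure:}
Section~\ref{sec:strategy} reduces the problem to one which does not involve the group, and outlines the proof. Section~\ref{sec:kernels} relates modules over the Hecke algebra to kernels on the building. The three modules which we need are constructed in Section~\ref{sec:modules}, and they are combined in Section~\ref{sec:main} to prove Theorem~\ref{th:main}. Theorems~\ref{th:KM} and~\ref{th:optimal} are proved in Section~\ref{sec:applications}.

\section{Strategy for Disproving Property T}\label{sec:strategy}

The Hecke algebra $\He$ has a basis $T_w$, $w\in W$, which we normalize so that
\begin{equation}\label{eq:mult}
T_sT_w=\begin{cases}
T_{sw}&\text{if }\ell(sw)>\ell(w),\\
q_s^{-1}T_{sw}+(1-q_s^{-1})T_w&\text{otherwise.}
\end{cases}
\end{equation}
It has the involution $T_w^*=T_{w^{-1}}$, and it acts on functions on $X$: the value $(T_wf)(x)$ is the average of $f(y)$ over the chambers with $\delta(x,y)=w$. Let $\He_J$ be the span of the $T_w$ with $w\in W_J$. Put
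\[
P_s=\frac{1+q_sT_s}{1+q_s},\qquad Q_s=1-P_s,\qquad \Delta=\sum_{s\in S}Q_s,\qquad Z=1-\frac{\Delta}{|S|}.
\]
To give an $\He$-module is to give idempotents $Q_s$ such that the operators $T_s=1-(1+q_s^{-1})Q_s$ satisfy the braid relations. Since $Z$ is the average of the $P_s$, the rule~\eqref{eq:mult} shows that
\begin{equation}\label{eq:convex}
\text{every power }Z^k\text{ is a convex combination of the elements }T_w.
\end{equation}

A \emph{unitary module} is a Hilbert space on which the $P_s$ act as orthogonal projections. It is thus an arrangement of subspaces $V_s$, the images of the $P_s$, and $\la\Delta v,v\ra=\sum d(v,V_s)^2$. All $T_w$ act as contractions. The vectors in $\bigcap V_s$ are called invariant. They form a submodule, and so does their orthogonal complement.

\begin{defi}
The algebra $\He$ has a \emph{gap} if there is $\lambda>0$ such that $\Delta\ge\lambda$ in every unitary module without nonzero invariant vectors.

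A function $\varphi\colon W\to\R$ is of \emph{positive type on $X$} if the kernel $\varphi(\delta(x,y))$ is symmetric and positive semidefinite. A function $\psi\colon W\to\R$ is of \emph{negative type on $X$} if $\psi(1)=0$, $\psi(w^{-1})=\psi(w)$, and $\sum c_xc_y\psi(\delta(x,y))\le0$ for all finitely supported real families $(c_x)$ with sum zero.
\end{defi}

The last condition is equivalent to the existence of a map $\xi$ from $X$ to a Hilbert space with $\psi(\delta(x,y))=\|\xi(x)-\xi(y)\|^2$. By Schoenberg's theorem it implies that $e^{-t\psi}$ is of positive type for all $t>0$, see~\cite[Appendix C]{BHV}.

\begin{obs}\label{ob:main}
Let $G$ act on $X$ with finite covolume.
\begin{itemize}
\item[a)] If $\He$ has a gap, then $G$ has property T.
\item[b)] If $G$ has property T, then every function of negative type on $X$ is bounded.
\end{itemize}
\end{obs}
\begin{proof}
For a $G$-invariant function $F\ge0$ on $X\times X$ we have
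\begin{equation}\label{eq:transport}
\sum_{x\in G\backslash X}\frac1{|G_x|}\sum_{y\in X}F(x,y)=\sum_{y\in G\backslash X}\frac1{|G_y|}\sum_{x\in X}F(x,y),
\end{equation}
since both sides equal the sum of $F(x,y)/|G_x\cap G_y|$ over the orbits of pairs. Given a unitary representation $\HH$ of $G$, consider, as in~\cite{Op}, the space of equivariant maps $f\colon X\to\HH$ with $\|f\|^2=\sum_{x\in G\backslash X}\|f(x)\|^2/|G_x|<\infty$. The operator $P_s$ averages over the panels of type $s$, and by~\eqref{eq:transport} it is an orthogonal projection. So this space is a unitary module. Its invariant vectors are the constant maps with values in $\HH^G$.

a) Let $(v_k)$ be a net of almost invariant unit vectors in $\HH$. For $x$ in a fixed set of orbit representatives let $f_k(x)$ be the projection of $v_k$ to $\HH^{G_x}$, and extend $f_k$ equivariantly. For every chamber $y$ we have $\|f_k(y)\|\le1$ and $\|f_k(y)-v_k\|\to0$. Because the covolume is finite, $\|f_k\|^2$ tends to the covolume and $\|Q_sf_k\|\to0$. The gap forces the existence of a nonzero invariant vector, so $\HH^G\neq0$.

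b) Let $\psi$ be of negative type and fix a chamber $o$. The function $g\mapsto\psi(\delta(o,go))$ is continuous and conditionally of negative type on $G$, so it is bounded by property T~\cite[Theorems 2.10.4 and 2.12.4]{BHV}. Since $\sqrt{\psi\circ\delta}$ is an invariant pseudometric, $\psi\circ\delta$ is bounded on $Y\times Y$ for every finite union of orbits $Y$. Choose $Y$ with $\vol(Y)>\vol(X\setminus Y)$, where $\vol$ denotes the sum of $|G_x|^{-1}$ over the orbits in a set. In the module which corresponds to the trivial representation,
\[
\la \mathbf 1_Y,T_w\mathbf 1_Y\ra\ge\la \mathbf 1_Y,T_w\mathbf 1_X\ra-\la \mathbf 1_X,T_w\mathbf 1_{X\setminus Y}\ra=\vol(Y)-\vol(X\setminus Y)>0 .
\]
Hence every $w$ is the Weyl distance between two chambers of $Y$.
\end{proof}

We will see that $\He$ has no gap exactly when there is an unbounded function of negative type on $X$. If $A_X$ is not positive definite, we prove that this is the case in three steps.

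The first step is to take a minimal $J$ for which $A_J$ is not positive definite. This matrix is either Lorentzian or semidefinite, and the reflection module shows that $\He_J$ has no gap.

The second step is to induce from $\He_J$ to $\He$. The usual scalar product on an induced module gives the coset of $u$ the weight $q_u$, and the total weight is usually infinite. There is a second scalar product, with weights $q_u^{-1}$. If $\sum_w q_w^{-1}$ converges, then almost invariant vectors can be induced, just as they can be induced from a lattice to the ambient group.

The third step treats the case where this series diverges. We deform the action of $W$ on its roots to an action of $\He$. The resulting function of negative type is unbounded if the sum of $q_r^{-1/2}$ over the reflections diverges, and a geometric argument shows that this covers all the cases left by the second step.

\section{Modules and Kernels}\label{sec:kernels}

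\subsection{Exhausting a building}
We recall the properties of the Davis realization $|X|$, see~\cite[Chapters 12 and 18]{Da}. It is a CAT(0) space, covered by compact sets $|x|$, $x\in X$, and a bounded set meets finitely many of them. For each point $p$ the set $R(p)=\{x: p\in|x|\}$ is a spherical residue, and every chamber $x$ has a point with $R(p)=\{x\}$. Each apartment is a convex copy of the Davis complex $\Sigma$, on which $W$ acts properly and cocompactly. The fixed set of a reflection in $\Sigma$ is called a wall. It is the intersection of two closed convex half-spaces, each of which is the union of the chambers on one side.

The next lemma is due to Caprace, Lou\'e and Thom~\cite[\S2.3]{CLT}. We include the short proof.

\begin{lem}\label{lem:exhaust}
For every chamber $o$ there is an exhaustion $\{o\}=C_0\subset C_1\subset\cdots$ of $X$ such that $C_{k+1}=C_k\cup R_k$, where $R_k$ is a spherical residue and $\proj_{R_k}(C_k)\subset C_k$.
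\end{lem}
\begin{proof}
We first show that if $p'\in|y|$ and $x=\proj_{R(p)}(y)$, then the points $p''\in[p,p']$ close to $p$ lie in $|x|$. Work in an apartment containing $x$ and $y$, and let $J$ be the type of $R(p)$. For $s\in J$, the half-space which contains $x$ but not its $s$-neighbor contains $y$, and hence $[p,p']$. If $p''$ is close to $p$ then $R(p'')\subset R(p)$. Among the chambers of the apartment containing $p''$, let $x'$ be one closest to $x$. If $x'\ne x$, then the wall of one of these half-spaces separates $x'$ from $x$. The point $p''$ lies on this wall, so it lies in the mirror image of $x'$, which is closer to $x$. Thus $x'=x$.

Now take $p_0$ with $R(p_0)=\{o\}$ and put $r(x)=d(p_0,|x|)$. Given $C_k$, choose $x\notin C_k$ with $r=r(x)$ minimal, choose $p\in|x|$ at distance $r$ from $p_0$, and let $R_k=R(p)$. The chambers are added in non-decreasing order of $r(\cdot)$, and they exhaust $X$. A chamber $y\in C_k\setminus R_k$ contains a point $p'\ne p$ with $d(p_0,p')\le r$. The interior points of $[p,p']$ are at distance less than $r$ from $p_0$. So $r(\proj_{R_k}(y))<r$, and $\proj_{R_k}(y)\in C_k$.
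\end{proof}

\subsection{Positivity}
For any chambers $x,y$ and any $w\in W$ we have
\begin{equation}\label{eq:average}
\frac1{q_w}\sum_{z:\ \delta(x,z)=w}T_{\delta(z,y)}=T_w^*\,T_{\delta(x,y)}.
\end{equation}
For $w=s$ this is~\eqref{eq:mult} together with the axioms of a building, and the general case follows by induction on $\ell(w)$.

A \emph{symmetric module} is an $\He$-module $M$ with a symmetric bilinear form, possibly indefinite or degenerate, for which all $Q_s$ are self-adjoint. For $J\subset S$ put $M_J=\sum_{s\in J}Q_sM$. This is an $\He_J$-submodule, and $T_wv-v\in M_J$ for all $w\in W_J$ and $v\in M$. For finitely supported maps $f,g\colon X\to M$ define
\[
\hat f(x)=\sum_y T_{\delta(x,y)}f(y),\qquad [f,g]=\sum_x\la f(x),\hat g(x)\ra .
\]
The form $[\cdot,\cdot]$ is symmetric.

The following is a variant of the main theorem of~\cite{CLT}, which in turn extends the unitarity theorem of Barbasch and Moy~\cite{BM}. As in~\cite{CLT}, the proof adds one residue at a time. We need a version which allows degenerate forms and makes no assumption on the automorphisms of the residues.

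\begin{lem}\label{lem:positive}
Let $M$ be a symmetric module whose form is positive semidefinite on $M_J$ for every spherical $J$. Then $[f,f]\ge\la\hat f(o),\hat f(o)\ra$ for all finitely supported $f\colon X\to M$ and all chambers $o$.
\end{lem}
\begin{proof}
Take the exhaustion from Lemma~\ref{lem:exhaust}. There is equality for maps supported on $C_0$. Assume the inequality for maps supported on $C_k$, let $J$ be the type of $R=R_k$, and put $D=R\cap C_k$. The set $D$ contains $\proj_R(o)$, so it is not empty.

The algebra $\He_J$ acts faithfully on $\ell^2(R)$, with $*$ acting as transposition. So we may regard matrices over $\He_J$ as real matrices. Consider the symmetric matrix $K=(T_{\delta(x,y)})_{x,y\in R}$. By~\eqref{eq:average},
\[
K^2=\zeta K,\qquad\text{where }\ \zeta=\sum_{w\in W_J}q_wT_wT_w^*\ge1 .
\]
Transposing shows that $\zeta$ commutes with $K$. The element $b=\zeta^{-1/2}$ is a polynomial in $\zeta$, so it lies in $\He_J$, and $K=(bK)^*(bK)$. Let $E$ be the diagonal idempotent matrix corresponding to $D$. Since $K$ is positive semidefinite, $EK$ and $EKE$ have the same image. Choose a real polynomial $\phi$ with $\phi(0)=0$ and $\phi(t)=1/t$ at the nonzero eigenvalues of $EKE$. Then $L=\phi(EKE)EK$ is a matrix over $\He_J$ satisfying $EL=L$ and $EKL=EK$.

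These matrices act on maps $R\to M$. Let $f$ be supported on $C_{k+1}$, let $g=(1-L)(f|_R)$, extended by zero, and let $f'=f-g$. Then $f'$ is supported on $C_k$, and $\hat g|_R=Kg$ vanishes on $D$. For $y\in C_k$ the chamber $y'=\proj_R(y)$ is in $D$, and therefore $\hat g(y)=T_{\delta(y,y')}\hat g(y')=0$. It follows that
\[
[f,f]=[f',f']+[g,g]\qquad\text{and}\qquad \hat f(o)=\widehat{f'}(o).
\]
All values of $Kg$ are congruent to $\sum_y g(y)$ modulo $M_J$, and some of them vanish. So all values of $Kg$, and of $bKg$, lie in $M_J$. Hence
\[
[g,g]=\sum_{x\in R}\la (bKg)(x),(bKg)(x)\ra\ge0 ,
\]
which completes the induction.
\end{proof}

\begin{cor}\label{cor:kernels}
Let $v$ be a vector in a symmetric module $M$.
\begin{itemize}
\item[a)] If $M$ is unitary, then $\varphi(w)=\la v,T_wv\ra$ is of positive type on $X$.
\item[b)] If the form is positive semidefinite on $M_S$, then $\psi(w)=\la v,v-T_wv\ra$ is of negative type on $X$.
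\end{itemize}
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:positive} to $f(x)=c_xv$. For b), note that $\hat f(o)\in M_S$ when $\sum c_x=0$.
\end{proof}

\subsection{Gaps and functions of negative type}
We can now imitate the usual proof of the Delorme--Guichardet theorem.

\begin{lem}\label{lem:DG}
The algebra $\He$ has a gap if and only if every function of negative type on $X$ is bounded.
\end{lem}
\begin{proof}
Suppose that there is no gap. Choose unit vectors $v_k$, in unitary modules without nonzero invariant vectors, with $\la\Delta v_k,v_k\ra\le4^{-k}$. The functions $\varphi_k(w)=\la v_k,T_wv_k\ra$ are of positive type. Since the $T_s$ are contractions and $\|T_sv_k-v_k\|\le2^{1-k}$, we have $0\le1-\varphi_k(w)\le2^{1-k}\ell(w)$. Thus $\psi=\sum_k k(1-\varphi_k)$ converges and is of negative type. In each of these modules $0\le Z\le1$ and $1$ is not an eigenvalue of $Z$, so $Z^jv_k\to0$ as $j\to\infty$. By~\eqref{eq:convex} we get $\inf\varphi_k\le0$, so $\sup\psi\ge k$ for all $k$.

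Conversely, let $\lambda$ be a gap and let $\psi$ be of negative type. Extend $\varphi=e^{-t\psi}$ to a linear functional on $\He$ by $\varphi(T_w)=\varphi(w)$. By~\eqref{eq:average}, $\varphi(T_u^*T_w)$ is the average of $\varphi(\delta(x,y))$ over the pairs with $\delta(o,x)=u$ and $\delta(o,y)=w$. Hence the form $\varphi(a^*a')$ on $\He$ is positive semidefinite. Left multiplication by $P_s$ is a self-adjoint idempotent, so the associated Hilbert space is a unitary module. The class $v$ of $1$ satisfies $\la v,T_wv\ra=\varphi(w)$. If $v'$ is the component of $v$ perpendicular to the invariant vectors, then
\[
\lambda\|v'\|^2\le\la\Delta v,v\ra\le t\sum_{s\in S}\psi(s).
\]
For small $t>0$ this gives $e^{-t\psi(w)}\ge1-2\|v'\|^2\ge1/2$ for all $w$.
\end{proof}

\section{Three Modules}\label{sec:modules}

\subsection{The reflection module}
We use the representation theory of dihedral Hecke algebras~\cite[Theorem 8.3.1]{GP}. If $m=m_{st}<\infty$, a complex simple module of $\He_{\{s,t\}}$ has dimension one or two. The two dimensional ones are indexed by the integers $1\le j<m/2$. In the $j$-th of them $Q_s$ and $Q_t$ have rank one, and $\tr(Q_sQ_t)$ is given by the right side of~\eqref{eq:eps} with $2\pi j/m$ in place of $2\pi/m$. In a unitary module this trace is the squared cosine of the angle between two lines, and it is largest for $j=1$. Therefore
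\begin{equation}\label{eq:local}
\cos\an{V_s}{V_t}\le\e_{st}\quad\text{in every unitary module.}
\end{equation}

We also have $\e_{st}\le\cos(\pi/m_{st})$. For $m_{st}=3$ this holds because $q_s=q_t$ and $\e_{st}=\sqrt{q_s}/(1+q_s)$. For $4\le m_{st}<\infty$ it holds because both $q_s+q_t$ and $2\sqrt{q_sq_t}$ are at most $(1+q_s)(1+q_t)/2$. Decreasing the $\e_{st}$ preserves the positive definiteness of a cosine matrix, as one sees by replacing the coordinates of a vector by their absolute values. So $A_J$ is positive definite for spherical $J$.

The next lemma is the well known deformation of the geometric representation of $W$; compare~\cite{CLT}.

\begin{lem}\label{lem:reflection}
Let $M$ be a space with a symmetric bilinear form, and let $e_s\in M$ be vectors with Gram matrix $A_X$. Then $Q_sv=\la v,e_s\ra e_s$ makes $M$ a symmetric module.
\end{lem}
\begin{proof}
The $Q_s$ are self-adjoint idempotents. If $m_{st}=2$, then $Q_s$ and $Q_t$ commute. If $3\le m_{st}<\infty$, then $0<\e_{st}<1$, so $M$ is the direct sum of the plane spanned by $e_s,e_t$ and its orthogonal complement. On the complement $T_s=T_t=1$. On the plane we have two idempotents of rank one with $\tr(Q_sQ_t)=\e_{st}^2\ne0,1$. Such a pair is unique up to conjugation, so it is the simple module with $j=1$, and the braid relation holds.
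\end{proof}

\begin{lem}\label{lem:minimal}
If $J\subset S$ is minimal such that $A_J$ is not positive definite, then $\He_J$ has no gap.
\end{lem}
\begin{proof}
Replacing $X$ by a residue, we may assume that $J=S$. By Lemma~\ref{lem:DG} it is enough to find an unbounded function of negative type. By interlacing, $A_X$ has exactly one eigenvalue $\lambda\le0$, counted with multiplicity. Let $u=\sum a_se_s$ be a corresponding eigenvector in the space $\R^S$ with the form $A_X$. Then $\la u,e_s\ra=\lambda a_s$, and so $\Delta u=\lambda u$.

Suppose that $\lambda=0$. Let $M=\R^S\oplus\R v$, where $\la v,v\ra=0$ and $\la v,e_s\ra=a_s$. The form is positive semidefinite on $M_S=\R^S$, so $\psi(w)=\la v,v-T_wv\ra$ is of negative type. Since $\Delta v=u$ and $\Delta u=0$, we have $\la v,v-Z^kv\ra=k\sum a_s^2/|S|$. By~\eqref{eq:convex}, $\psi$ is unbounded.

Suppose that $\lambda<0$. This is the Lorentzian case treated in~\cite{CLT}, and the function below is the kernel $\log\cosh d$ of Faraut and Harzallah~\cite{FH}. Let $M=\R^S$, normalize $u$ so that $\la u,u\ra=-1$, and put
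\[
\chi(w)=-\la u,T_wu\ra,\qquad \gamma_x=\chi(\delta(o,x)).
\]
The form is positive definite on $u^\perp$, so $\la v,v\ra\ge-\la v,u\ra^2$ for all $v\in M$. Lemma~\ref{lem:positive} applies, because the matrices $A_I$ with $I$ spherical are positive definite. For $f(x)=c_xu$ it gives
\[
-\sum c_xc_y\chi(\delta(x,y))\ge-\Big(\sum c_x\gamma_x\Big)^2 .
\]
Thus the kernel $N(x,y)=\gamma_x\gamma_y-\chi(\delta(x,y))$ is positive semidefinite. As $N(x,x)=\gamma_x^2-1$, we get $|\gamma_x|\ge1$ and $|N(x,y)|<|\gamma_x\gamma_y|$. So $\chi(\delta(x,y))$ has the sign of $\gamma_x\gamma_y$. Since $\chi(s)=1+(1+q_s^{-1})\la u,e_s\ra^2>0$ and $\gamma_o=1$, all $\gamma_x$ are positive. Now
\[
\log\chi(\delta(x,y))=\log\gamma_x+\log\gamma_y-\sum_{k\ge1}\frac1k\left(\frac{N(x,y)}{\gamma_x\gamma_y}\right)^k ,
\]
and the Schur product theorem shows that $\log\chi$ is of negative type. It is unbounded by~\eqref{eq:convex}, because $-\la u,Z^ku\ra=(1-\lambda/|S|)^k\to\infty$.
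\end{proof}

\subsection{The induced module}
Let $W^J$ be the set of shortest representatives of the cosets $uW_J$. For $u\in W^J$ and $s\in S$, either $su\in W^J$, or $su=ut$ with $t\in J$ and $\ell(su)>\ell(u)$. The following construction is a vector valued form of Deodhar's parabolic modules~\cite{De}. The weights $q_u^{-1}$ are those of the Metropolis chains of Diaconis and Ram~\cite{DR}.

\begin{lem}\label{lem:induced}
Let $N$ be a unitary $\He_J$-module, and let $M$ be the Hilbert space of maps $f\colon W^J\to N$ with $\|f\|^2=\sum_u q_u^{-1}\|f(u)\|^2<\infty$. The following formulas make $M$ a unitary $\He$-module:
\begin{align*}
(P_sf)(u)=(P_sf)(su)&=\frac{q_sf(u)+f(su)}{q_s+1}&&\text{if } su\in W^J,\ \ell(su)>\ell(u),\\
(P_sf)(u)&=P_t\big(f(u)\big)&&\text{if } su=ut,\ t\in J.
\end{align*}
\end{lem}
\begin{proof}
The first formula is the average over $\{u,su\}$ with respect to the weights, so each $P_s$ is an orthogonal projection. It suffices to check the relations of $\He$ on finitely supported maps.

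Put $T'_s=q_s^{-1}T_s^{-1}=T_s-(1-q_s^{-1})$ and $T'_w=q_w^{-1}(T_{w^{-1}})^{-1}$. Then $T'_w$ is the product of the $T'_s$ along any reduced word for $w$, and it differs from $T_w$ by a combination of shorter basis elements. Hence $\He$ is a free right $\He_J$-module with basis $T'_u$, $u\in W^J$. We identify a finitely supported $f$ with $\sum T'_u\otimes f(u)\in\He\otimes_{\He_J}N$. In the first case of the lemma,
\[
T_sT'_u=T'_{su}+(1-q_s^{-1})T'_u,\qquad T_sT'_{su}=q_s^{-1}T'_u .
\]
In the second case $q_s=q_t$ and $T'_sT'_u=T'_uT'_t$, so $T_sT'_u=T'_uT_t$. Substituting in $P_s=(1+q_sT_s)/(1+q_s)$, we see that the stated formulas describe the action of $\He$ on $\He\otimes_{\He_J}N$.
\end{proof}

\begin{cor}\label{cor:inherit}
Suppose that $\sum_{w\in W}q_w^{-1}<\infty$. If $\He$ has a gap, then so does $\He_J$ for every $J\subset S$.
\end{cor}
\begin{proof}
Let $\lambda$ be a gap for $\He$, and let $N$ be a unitary $\He_J$-module without nonzero invariant vectors. An invariant vector $f\in M$ is constant by the first formula, and $f(1)$ is invariant in $N$ by the second. So $f=0$, and $\Delta\ge\lambda$ on $M$.

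Let $v\in N$ be a unit vector. The constant map $f\equiv v$ belongs to $M$, with $\|f\|^2=c=\sum_{u\in W^J}q_u^{-1}$. The vector $(Q_sf)(u)$ equals $Q_tv$ if $t=u^{-1}su\in J$, and is zero otherwise. For a fixed $u$, different $s$ give different $t$. Therefore
\[
\lambda c\le\sum_{s\in S}\|Q_sf\|^2\le c\sum_{t\in J}\|Q_tv\|^2 .\qedhere
\]
\end{proof}

\subsection{The root module}
Let $\Phi=\Phi^+\sqcup\Phi^-$ be the root system in the geometric representation of $W$, with simple roots $\alpha_s$ and form $(\alpha_s\,|\,\alpha_t)=-\cos(\pi/m_{st})$. Let $r_\alpha$ be the reflection in $\alpha$, and let $\mathcal R$ be the set of reflections. The theorem of~\cite{BJS} rests on the fact that $\Phi^+$ is almost invariant under $W$. We deform this argument. Deformations of permutation modules by means of a height function are studied in general by Rains and Vazirani~\cite{RV}.

Define a measure on $\Phi$ by
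\[
\mu(\alpha)=q_{r_\alpha}^{-1/2},\qquad \mu(-\alpha)=q_{r_\alpha}^{1/2}\qquad(\alpha\in\Phi^+).
\]

\begin{lem}\label{lem:roots}
The operators
\[
(P_sf)(\alpha)=\frac{\mu(\alpha)f(\alpha)+\mu(s\alpha)f(s\alpha)}{\mu(\alpha)+\mu(s\alpha)}
\]
define an action of $\He$ on the space of all functions $\Phi\to\R$.
\end{lem}
\begin{proof}
We claim that
\begin{equation}\label{eq:mu}
\mu(s\alpha)=q_s^{-1}\mu(\alpha)\qquad\text{whenever }(\alpha\,|\,\alpha_s)<0 .
\end{equation}
If $\alpha$ is positive, then $r_\alpha\alpha_s=\alpha_s-2(\alpha\,|\,\alpha_s)\alpha$ is a positive root other than $\alpha_s$, so $sr_\alpha\alpha_s$ is positive too. Hence $\ell(sr_\alpha s)=\ell(r_\alpha s)+1=\ell(r_\alpha)+2$, which gives~\eqref{eq:mu}. The case $\alpha=-\alpha_s$ is immediate. For the other negative roots, apply the first case to $-s\alpha$.

The $P_s$ are idempotents. Suppose that $W'=\la s,t\ra$ is finite, and consider an orbit of $W'$ in $\Phi$. It contains a root $\beta$ with $(\beta\,|\,\alpha_s)\le0$ and $(\beta\,|\,\alpha_t)\le0$, and the stabilizer of $\beta$ in $W'$ is $W_I$ for some $I\subset\{s,t\}$. So $u\mapsto u\beta$ identifies $(W')^I$ with the orbit. If $u,su\in(W')^I$ and $\ell(su)>\ell(u)$, then $u^{-1}\alpha_s$ is a non-negative combination of $\alpha_s$ and $\alpha_t$, so $(u\beta\,|\,\alpha_s)\le0$. The inequality is strict since $su\beta\ne u\beta$, and so $\mu(su\beta)=q_s^{-1}\mu(u\beta)$. If $su\notin(W')^I$, then $s$ fixes $u\beta$. The same holds for $t$. Thus $P_s$ and $P_t$ act on the functions on this orbit by the formulas of Lemma~\ref{lem:induced} for $\He_I\subset\He_{\{s,t\}}$, with $N=\R$ the trivial module. In particular the braid relation holds.
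\end{proof}

\begin{cor}\label{cor:reflections}
If $\He$ has a gap, then $\sum_{r\in\mathcal R}q_r^{-1/2}<\infty$.
\end{cor}
\begin{proof}
We may assume that $W$ is infinite. Let $h$ be the indicator function of $\Phi^+$, let $F$ be the space of finitely supported functions on $\Phi$, and let $M=\R h\oplus F$. The function $Q_sh$ is supported on $\{\pm\alpha_s\}$, so $M$ is a module and $M_S\subset F$. Define a symmetric bilinear form on $M$ by $\la h,h\ra=0$, and by $\la f,g\ra=\int fg\,d\mu$ if $f$ or $g$ is in $F$. Summing over the orbits of $s$ gives $\la Q_sf,g\ra=\int (Q_sf)(Q_sg)\,d\mu$, so $M$ is a symmetric module. By Corollary~\ref{cor:kernels} the function $\psi(w)=\la h,h-T_wh\ra$ is of negative type, and by Lemma~\ref{lem:DG} it is bounded by a constant $C$.

The function $h-Z^kh$ lies in $M_S$, so its integral is zero. Since $0\le Z^kh\le1$, it is non-negative on $\Phi^+$ and non-positive on $\Phi^-$. Using~\eqref{eq:convex} we obtain
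\[
\|h-Z^kh\|_{L^1(\mu)}=2\la h,h-Z^kh\ra\le2C .
\]
Let $g$ be a pointwise limit of a subsequence of the averages $\frac1k\sum_{j<k}Z^jh$. Then $0\le g\le1$ and $\Delta g=0$, and $\|h-g\|_{L^1(\mu)}\le2C$ by Fatou's lemma. Each $Q_sg=Q_s(g-h)+Q_sh$ is integrable, so
\[
0=\int g\,\Delta g\,d\mu=\sum_{s\in S}\int(Q_sg)^2\,d\mu .
\]
Hence $g$ is $W$-invariant, and in particular $g(-\alpha)=g(\alpha)$. For $\alpha\in\Phi^+$ the values of $|h-g|$ at $\alpha$ and $-\alpha$ add up to $1$, and $\mu(-\alpha)\ge\mu(\alpha)$. Therefore $\mu(\Phi^+)\le\|h-g\|_{L^1(\mu)}\le2C$.
\end{proof}

\section{Main Result}\label{sec:main}

\subsection{Counting reflections}
The next lemma shows that the conclusion of Corollary~\ref{cor:reflections} implies the hypothesis of Corollary~\ref{cor:inherit}. We use a theorem of Caprace and Fujiwara~\cite[Section 4]{CF} (see also~\cite[Theorem 5.4]{BF}): if $W$ is irreducible and neither finite nor affine, then some $g\in W$ acts on the Davis complex $\Sigma$ as a hyperbolic isometry with a \emph{contracting} axis $L$. This means that there is $D>0$ such that the nearest point projection $\pi\colon\Sigma\to L$ sends every ball disjoint from $L$ to a set of diameter at most $D$.

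\begin{lem}\label{lem:growth}
If $\sum_{r\in\mathcal R}q_r^{-1/2}<\infty$, then $\sum_{w\in W}q_w^{-1}<\infty$.
\end{lem}
\begin{proof}
The second series is multiplicative in direct products, so we may assume that $W$ is irreducible and infinite. Then $\mathcal R$ is infinite, so $q_s>1$ for some $s$. If $W$ is affine, then $W_{S\setminus\{s\}}$ is finite, and $s$ occurs with bounded gaps in every reduced word. In this case $q_w$ grows exponentially in $\ell(w)$, while $W$ has polynomial growth, and we are done.

In the remaining case take $g,L,\pi,D$ as above. We will attach to each $w$ a wall whose closest point to a base point $p_0$ is near $wp_0$.

\smallskip
\emph{Step 1. If $d(\pi x,\pi y)>6D$, then $[x,y]$ passes within $8D$ of $\pi y$.}

This is a standard property of contracting lines. Consider first a segment $[x',y']$ which stays at distance at least $2D$ from $L$, and put $l=d(\pi x',\pi y')$. Its parts within $d(x',L)$ of $x'$ and within $d(y',L)$ of $y'$ each project to a set of diameter at most $D$. The rest has length at most $l$, and is covered by at most $1+l/(2D)$ balls of radius $D$ disjoint from $L$. So $l\le3D+l/2$, that is, $l\le6D$. It follows that $[x,y]$ comes within $2D$ of $L$. The last point $z$ at which it does so satisfies $d(\pi z,\pi y)\le6D$, and hence $d(z,\pi y)\le 8D$.

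\smallskip
\emph{Step 2. There is a wall $\wl$ such that $\pi(\wl)$ is bounded.}

The line $L$ meets chambers which are arbitrarily far apart, and it meets every wall separating them. So it meets infinitely many walls. Only finitely many walls pass through a given point, so some wall $\wl$ meets $L$ without containing it. If $\wl$ contained a ray of $L$, then $g^k\wl$ would pass through a fixed point of $L$ for infinitely many $k$. A nontrivial power of $g$ would then preserve $\wl$, forcing $L\subset\wl$. Hence $\wl\cap L$ is bounded and not empty, and the convex function $d(\cdot,\wl)$ tends to infinity at both ends of $L$. Fix $p\in\wl\cap L$. For $y\in\wl$ the segment $[p,y]$ lies in $\wl$, so by Step 1 either $d(p,\pi y)\le6D$ or $d(\pi y,\wl)\le8D$. Thus $\pi(\wl)$ is bounded.

\smallskip
\emph{Step 3. There are walls $\wl_+,\wl_-$, a point $p_0$ and a constant $C$ with the following property: for every $x\in\Sigma$, the nearest point to $x$ on one of these two walls is within $C$ of $p_0$.}

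Take $p_0\in L$. Translating $\wl$ by powers of $g$, we get walls $\wl_\pm$ whose projections lie on opposite sides of $p_0$, at distance more than $6D$ from it. Given $x$, choose the sign so that $\pi(\wl_\pm)$ is at distance more than $6D$ from $\pi x$, and let $y$ be the point of $\wl_\pm$ nearest to $x$. By Step 1, the segment $[x,y]$ contains a point $z$ within $8D$ of the bounded set $\pi(\wl_\pm)$. The point $y$ is also the point of $\wl_\pm$ nearest to $z$. So $y$ lies in a bounded set which does not depend on $x$.

\smallskip
Let $r_\pm$ be the reflections in $\wl_\pm$. For $w\in W$ apply Step 3 to $x=w^{-1}p_0$, and put $r(w)=wr_\pm w^{-1}$ with the resulting sign. The point nearest to $p_0$ on the wall of $r(w)$ is within $C$ of $wp_0$. So $r(w)=r(w')$ implies $d(wp_0,w'p_0)\le2C$, and the fibers of the map $w\mapsto r(w)$ have bounded size. By the deletion condition $q_{uv}\le q_uq_v$ for all $u,v\in W$. Thus $q_{r(w)}\le q_w^2\max(q_{r_+},q_{r_-})$, and $q_w^{-1}$ is at most a constant times $q_{r(w)}^{-1/2}$. Summing over $w$ proves the lemma.
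\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
We first prove a version which does not mention a group. It will also be used in Section~\ref{sec:applications}.

\begin{theorem}\label{th:equivalence}
For a regular locally finite building $X$ the following are equivalent:
\begin{itemize}
\item[a)] the matrix $A_X$ is positive definite;
\item[b)] the Hecke algebra $\He$ has a gap;
\item[c)] every function of negative type on $X$ is bounded.
\end{itemize}
These conditions imply that $\sum_{w\in W}q_w^{-1}<\infty$.
\end{theorem}
\begin{proof}
Conditions b) and c) are equivalent by Lemma~\ref{lem:DG}, and a) implies b) by~\eqref{eq:local} and Theorem~\ref{th:Kas}.

Assume b). By Corollary~\ref{cor:reflections} and Lemma~\ref{lem:growth} the series $\sum q_w^{-1}$ converges. By Corollary~\ref{cor:inherit} every $\He_J$ has a gap. If $A_X$ were not positive definite, a minimal $J$ for which $A_J$ is not positive definite would contradict Lemma~\ref{lem:minimal}.
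\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $A_X$ is positive definite, then $\He$ has a gap, and $G$ has property T by Observation~\ref{ob:main}~a). Otherwise there is an unbounded function of negative type on $X$. It gives the required map to a Hilbert space, and by Observation~\ref{ob:main}~b) the group $G$ does not have property T.
\end{proof}

\begin{remark}
In particular, property T for such groups depends only on $(W,S)$ and on the numbers $q_s$. It depends neither on the group nor on the isomorphism type of the building. It is also inherited by all groups which act with finite covolume on a residue of $X$.
\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Property T for Kac-Moody groups}
We recall the facts which we need, see~\cite[Chapter 8]{AB} and~\cite{Re}. The group $\Lambda$ acts chamber-transitively on two buildings $X_\pm=\Lambda/B_\pm$ of type $(W,S)$ with all $q_s=q$. Here $m_{st}=2,3,4,6$ when $c_{st}c_{ts}=0,1,2,3$, and $m_{st}=\infty$ otherwise. We have $B_+=T\ltimes U_+$ with $T$ finite, and
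\begin{equation}\label{eq:Birkhoff}
\Lambda=\bigsqcup_{w\in W}B_+wB_-,\qquad |B_+\cap wB_-w^{-1}|=|T|\,q^{\ell(w)} .
\end{equation}
Let $\Gamma\subset U_+$ be the group generated by the simple root subgroups $U_s\simeq\F_q$, and let $o\in X_-$ be the chamber fixed by $B_-$. Every $u\in U_s\setminus\{1\}$ satisfies $\delta(o,uo)=s$. Multiplying such elements along reduced words, we get
\begin{equation}\label{eq:onto}
\{\delta(o,go): g\in\Gamma\}=W .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:KM}]
The buildings $X_\pm$ have the same cosine matrix $A_X$. If some $m_{st}=\infty$, it has a singular principal submatrix. Otherwise~\eqref{eq:eps} reads $\e_{st}=\sqrt{c_{st}c_{ts}}\,\sqrt q/(q+1)$. So the condition in the theorem says precisely that $A_X$ is positive definite.

Suppose that it holds. Then $\sum q^{-\ell(w)}<\infty$ by Theorem~\ref{th:equivalence}. By~\eqref{eq:Birkhoff} the discrete group $B_+$ acts with finite covolume on $X_-$, and $\Lambda$ acts with finite covolume on the building $X_+\times X_-$, whose matrix is $A_X\oplus A_X$. By Theorem~\ref{th:main} both groups have property T, and so does the finite index subgroup $U_+$ of $B_+$.

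If the condition fails, take an unbounded function $\psi$ of negative type on $X_-$. The function $g\mapsto\psi(\delta(o,go))$ is conditionally of negative type on $\Lambda$, and it is unbounded on $\Gamma$ by~\eqref{eq:onto}. So no group between $\Gamma$ and $\Lambda$ has property T.

Finally, the closure of the image of $\Lambda$ in $\Aut(X_+)$ is chamber-transitive. It is generated by the compact stabilizers of the panels of one chamber, so it is unimodular, and Theorem~\ref{th:main} applies directly.
\end{proof}

\begin{example}\label{ex:regular}
Suppose that the diagram is a simply laced $k$-regular graph, a case considered in~\cite[Section 6.2]{Ka}. Then $\rho=k$, and the condition is $q+2+q^{-1}>k^2$. So $\Lambda$ has property T if and only if
\[
q\ge k^2-2 .
\]
For instance, let the diagram be a prism, that is, the Cartesian product of an $N$-cycle and an edge. Then $\Lambda$ has property T for $q\ge7$, and does not have it for $q=2,3,4,5$. Among the eigenvalues of the prism are the numbers $1+2\cos(2\pi j/N)$. So for $q\le5$ the number of negative eigenvalues of $A_X$ grows linearly with $N$.
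\end{example}

\subsection{Groups with prescribed angles}
We will realize an arbitrary cosine matrix by collecting simple root subgroups into commuting blocks. The angle between two blocks is controlled by the following lemma.

\begin{lem}\label{lem:blocks}
Let $S_1\sqcup S_2$ be a finite bipartite graph with degrees at most $d$, and let $P_s$ be orthogonal projections onto subspaces $V_s$ indexed by its vertices. Suppose that $\cos\an{V_s}{V_t}\le\e$ for adjacent $s,t$, that all other pairs of projections commute, and that $d\e<1$. Then
\[
\cos\an{\textstyle\bigcap_{s\in S_1}V_s}{\textstyle\bigcap_{t\in S_2}V_t}\le d\e .
\]
\end{lem}
\begin{proof}
Put $Q_s=1-P_s$, and let $Q$ be the projection onto $V_s^\perp\cap V_t^\perp$. Then $Q_sP_t=(1-Q)Q_s-(Q_sQ_t-Q)Q_t$. Passing to orthogonal complements does not change the angle between two subspaces~\cite[Section 3.1]{Ka}, so
\begin{equation}\label{eq:step}
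\|Q_sP_tv\|\le\|Q_sv\|+\cos\an{V_s}{V_t}\|Q_tv\| .
\end{equation}

Let $E_i=\prod_{s\in S_i}P_s$, let $E$ be the projection onto the intersection of all the $V_s$, and put $\nu(v)=\max_s\|Q_sv\|$. Suppose that $E_1v=v$, and apply the projections $P_t$, $t\in S_2$, one after another. The norms $\|Q_t\cdot\|$ with $t\in S_2$ never increase, and they end at zero. For $s\in S_1$ the norm $\|Q_s\cdot\|$ starts at zero. By~\eqref{eq:step} it increases at most $d$ times, each time by at most $\e\nu(v)$. Hence $\nu(E_2v)\le d\e\,\nu(v)$. Also $\|v-E_2v\|\le|S_2|\,\nu(v)$.

The same holds with the indices exchanged. So the alternating products of $E_1$ and $E_2$ converge geometrically, necessarily to $E$, and $\|(E_1E_2E_1)^k-E\|=O((d\e)^{2k})$. The operator on the left is the $k$-th power of the self-adjoint operator $E_1E_2E_1-E$, whose norm is $\|E_1E_2-E\|^2$. Taking $k$-th roots finishes the proof.
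\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:optimal}]
Let $p$ be a large prime. Let $d_{ij}$ be the largest integer smaller than $\e_{ij}\sqrt p$, or $0$ if $\e_{ij}=0$. Consider the graph whose vertex set $S$ is the union of the blocks $S_i=\{i\}\times\Z/p\Z$, $1\le i\le n$, and in which $(i,x)$ is joined to $(j,x+1),\dots,(j,x+d_{ij})$ for $i<j$. Take a simply laced Kac-Moody group over $\F_p$ with this diagram, let $G$ be its subgroup $\Gamma$, and let $G_i$ be generated by the $U_s$ with $s\in S_i$.

The groups $U_s$ and $U_t$ commute unless $s$ and $t$ are adjacent, so the $G_i$ are finite and abelian. For adjacent $s,t$ they generate a Heisenberg group of order $p^3$, and the cosine of the angle between their fixed subspaces is at most $p^{-1/2}$ in any unitary representation~\cite[Section 4]{EJ}. Lemma~\ref{lem:blocks} gives
\[
\cos\an{\HH^{G_i}}{\HH^{G_j}}\le d_{ij}/\sqrt p
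\]
in every unitary representation of $\la G_i,G_j\ra$. This bound is at most $\e_{ij}$. It is also less than $1$, so $\la G_i,G_j\ra$ has property T by Theorem~\ref{th:Kas}. Thus $G$ is an $A$-group.

Let $\lambda_p$ be the smallest eigenvalue of $A_X$, where $X=X_-$. On the vectors which are constant on each block, $A_X$ acts as the $n\times n$ cosine matrix with entries $-d_{ij}\sqrt p/(p+1)$. This matrix tends to $A$ as $p\to\infty$. So $\limsup\lambda_p$ is at most the smallest eigenvalue of $A$. If $\lambda_p\le0$, then $G$ does not have property T, as we saw in the proof of Theorem~\ref{th:KM}. This happens for large $p$ if $A$ has a negative eigenvalue.

It remains to show that $\kappa(G,\bigcup G_i)\le\sqrt{8\lambda_p}$ when $\lambda_p>0$. In this case the module $\R^S$ of Lemma~\ref{lem:reflection} is unitary, and it contains a unit vector $u$ with $\Delta u=\lambda_pu$. By Corollary~\ref{cor:kernels} there is a unitary representation $\HH$ of $G$ with a unit vector $v$ such that $\la v,gv\ra=\la u,T_{\delta(o,go)}u\ra$. For $g\in G_i$ the element $w=\delta(o,go)$ is the product of a subset $I\subset S_i$. The vectors $e_s$, $s\in I$, are orthonormal, so $T_w=1-(1+p^{-1})\sum_{s\in I}Q_s$. Therefore $\|gv-v\|^2\le4\la\Delta u,u\ra=4\lambda_p$.

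On the other hand $\la u,Z^ku\ra\to0$, so~\eqref{eq:convex} and~\eqref{eq:onto} give $\sup_{g\in G}\|gv-v\|\ge\sqrt2$. Hence the component of $v$ perpendicular to $\HH^G$ has length at least $1/\sqrt2$. After normalization it is moved by at most $\sqrt{8\lambda_p}$ by each element of $\bigcup G_i$.
\end{proof}

\begin{remark}
The groups $\la G_i,G_j\ra$ in this construction have property T, but they are usually infinite. We do not know whether they can always be chosen finite. For a singular positive semidefinite $A$ the proof gives arbitrarily small Kazhdan constants, and it does not decide whether the value $0$ is attained.
\end{remark}

\end{document}
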